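# Three-dimensional gravity waves: longer lifespans on large tori and global solutions of large norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study gravity water waves in infinite depth with non-localized data. On the torus of side $R$, data of Sobolev size $\varepsilon$ give solutions up to time $R^{4/3-\delta}\varepsilon^{-2}$. If $\varepsilon$ is polynomially small in $R$, this improves to $R^{2-\delta}\varepsilon^{-2}$. The previous bound was $R\varepsilon^{-2}(\log R)^{-2}$. On the plane we prove global existence for data of arbitrarily large Sobolev and critical norm, provided their linear evolution is small in $L^4_{t,x}$.

## 1. Introduction

Let $\mathbb T_R=(\mathbb R/R\mathbb Z)^2$ for $1\le R<\infty$, and $\mathbb T_\infty=\mathbb R^2$. We consider
$$h_t=G\phi,\qquad \phi_t=-h-\tfrac12|\nabla\phi|^2+\tfrac12(1+|\zeta|^2)B^2\qquad\text{on }\mathbb T_R .$$
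Here $G=G(h)$ is the Dirichlet–Neumann operator of $\{x_3<h\}$, and
$$\zeta=\nabla h,\qquad B=\frac{G\phi+\zeta\cdot\nabla\phi}{1+|\zeta|^2},\qquad V=\nabla\phi-B\zeta .$$
Put $\Lambda=|D|^{1/2}$, $U=h+i\Lambda\phi$, and
$$\|(h_0,\phi_0)\|_N=\|h_0\|_{H^{N+1/2}}+\|\Lambda\phi_0\|_{H^N},\qquad E(t)=\|U\|_{L^2}+\|\zeta\|_{H^{N-1}}+\|(V,B)\|_{H^{N-1/2}} .$$

### Known results

On the plane, Germain–Masmoudi–Shatah [GMS] and Wu [W2] proved global existence for small localized data. Zheng [Z] reduced the weight to $|x|^\alpha$ for any $\alpha>0$. He also obtained the lifespan $e^{c/\varepsilon}$ assuming only $\|(h_0,\phi_0)\|_N\le\varepsilon$ with $N\ge11$. Recently Ifrim–Pineau–Tataru [IPT] proved global well-posedness at low regularity and without localization, for data small in the critical space $\dot B^2_{2,1}\times\dot B^{5/2}_{2,1}$.

On large tori, the best results known to us are Zheng's [Z]:

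- the lifespan $R\varepsilon^{-2}(\log R)^{-2}$, for $N\ge11$ and $1\ll R\le e^{c/\varepsilon}$;
- the lifespan $R^{12/11-O(1/N)}\varepsilon^{-6/11+O(1/N)}$, for $N\geq 41$, $R\ge\varepsilon^{-3/5}$ and data that are also small in a weighted norm.

### New results

**Theorem 1.** *Let $N\ge11$ and $\delta>0$. There are $c,C>0$, depending only on $N$ and $\delta$, with the following property. If $1\le R\le\infty$ and $\|(h_0,\phi_0)\|_N\le\varepsilon\le c$, then the solution exists and satisfies $E(t)\le C\varepsilon$ for*
$$0\le t<c\,R^{4/3-\delta}\varepsilon^{-2}.$$

**Theorem 2.** *If moreover $R<\infty$ and $\varepsilon\le R^{-1100}$, the same holds for $0\le t<c\,R^{2-\delta}\varepsilon^{-2}$.*

**Theorem 3.** *Let $R=\infty$ and $N\ge30$. For every $M>0$ there is $\theta>0$ with the following property. If*
$$\|(h_0,\phi_0)\|_N\le M,\qquad \|e^{-it\Lambda}U_0\|_{L^4([0,\infty)\times\mathbb R^2)}\le\theta,$$
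*then the solution exists for all $t\ge0$ and $E(t)\le C(N,M)$.*

Theorem 1 improves both periodic results of [Z] by a power of $R$. It needs no weight and no relation between $R$ and $\varepsilon$. Its case $R=\infty$ is known from [IPT]. We do not know whether $4/3$ is optimal.

In Theorem 2, the time $R^2\varepsilon^{-2}$ is the cubic time scale of a wave of amplitude $\varepsilon/R$ filling the torus. Any exponent above $2$, applied to $1$-periodic data, would give a lifespan longer than cubic on the fixed torus. The number $1100$ is not optimized.

Theorem 3 needs more regularity than [IPT], but no smallness of the critical norm. For example, take any Schwartz function $f$ and set $U_0=k^{-1/2}\sum_{j=1}^kf(\cdot-x_j)$. As the points $x_j$ separate, the Sobolev and critical Besov norms of $U_0$ tend to those of $f$. The $L^4$ norm above tends to $k^{-1/4}\|e^{-it\Lambda}f\|_{L^4}$. So the theorem applies for large $k$, however large $f$ is.

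### Method

Zheng controls the energy by an $L^2_tL^\infty_x$ norm, whose bound starts to deteriorate when waves wrap around the torus, at time $R$. But high frequencies travel slowly, so it suffices to control low frequencies in $L^2_t$ along slow Lipschitz curves. We prove this bound, and the $L^4$ Strichartz estimate, without loss up to time $R^{4/3-\delta}$. A Hamilton–Jacobi weight turns the bound along curves into a bilinear estimate for the quasilinear flow.

We use normal forms [Sh], modified energies [HIT], and the unknowns of [ABZ]. Closing energy estimates with translation-invariant bilinear bounds is the strategy of [IT, IPT]. Our weight is related to those of Doi [D] and Alinhac [A].

### Conventions

We use the local theory ([W1, L, ABZ]; see [Z, §2.1] for the present setting) only qualitatively. Smooth data have a unique smooth solution, which continues while $E$ is bounded and the Taylor coefficient is at least $1/2$. General solutions are limits of smooth ones. It therefore suffices to prove a priori bounds for smooth solutions. On the torus we subtract the conserved mean of $h$.

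We may assume $\delta\le1/20$, and we put $T_R=R^{4/3-\delta}$. Implicit constants depend only on $N$ and $\delta$. We write $f^y=f(\cdot-y)$ and $\langle\mu\rangle=\max(\mu,1)$.

The Littlewood–Paley projections are $\dot P_\mu$, $\mu\in2^{\mathbb Z}$. We set $P_\lambda=\dot P_\lambda$ for $\lambda\ge2$ and $P_1=1-\sum_{\lambda\ge2}P_\lambda$. "Frequency $\sim\mu$" means spectrum in $\mu$ times a fixed large annulus. A *cutoff* at frequency $\lambda$ is $Q=\chi(D/\lambda)$, with $\chi\in C_c^\infty(\mathbb R^2\setminus0)$ real and radial.

## 2. Linear estimates

**Lemma 2.1.** *Let $S\subset\mathbb R^2$ have diameter $O(r)$, with $r\le1$. On a neighbourhood of $S$ of fixed size, let $F$ be bounded in $C^3$, with $|\nabla F|\gtrsim1$ and with level curves of curvature $\gtrsim1$. If $0<w\le r$, the number of points of a translate of $Y^{-1}\mathbb Z^2$ in $S\cap\{|F-\tau|\le w\}$ is*
$$\lesssim 1+Y^2rw+rw^{-1/2}+Y\min(r,w^{1/2}).$$

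*Proof.* Split into $O(1)$ pieces and exchange the axes if necessary. The points then lie within vertical distance $O(w)$ of a graph $x_2=g(x_1)$, with $|g''|\sim1$, over an interval of length $O(r)$.

The trivial bound $(1+Yr)(1+Yw)$ suffices if $Yw\gtrsim1$, or $Yr\le1$, or $r\le w^{1/2}$. Otherwise use the Fejér kernel of order $H\sim(Yw)^{-1}$ and van der Corput's second derivative test [GK, Theorem 2.2]. The count is
$$\lesssim \frac{Yr}H+\frac1H\sum_{1\le k\le H}\Big(Yr\sqrt{k/Y}+\sqrt{Y/k}\Big)\lesssim Y^2rw+rw^{-1/2}+Yw^{1/2}.\qquad\square$$

The next lemma is proved by induction on scales, in the spirit of [G].

**Lemma 2.2.** *There is $c=c(\delta)>0$ with the following property. Let $\Psi$ be real and Lipschitz on $[0,1]\times J$, with $|J|\ge1$, and let its weak mixed derivative satisfy $|\Psi_{ts}-1|\le c$. Then the kernel $e^{i\Psi(t,s)}$ defines an operator $L^2(J)\to L^2(0,1)$ of norm $\lesssim|J|^\delta$.*

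*Proof.* Let $A(X)$ be the supremum of these norms over $|J|\le X$, so that $A(1)\le1$. Fix an integer $n$ with $n^\delta\ge12$, and put $c=n^{-3/2}$. It suffices to prove $A(nX)\le12A(X)$ for integers $X\ge 1$.

Split $J$ into intervals $J_k=[s_k,s_k+X]$, $0\le k<n$. The image of $f$ is $\sum_ke^{i\Psi(t,s_k)}g_k(t)$, where
$$g_k(t)=\int_{J_k}e^{i(\Psi(t,s)-\Psi(t,s_k))}f(s)\,ds .$$
The vector $g=(g_k)$ satisfies $\|g\|_2\le A(X)\|f\|_2$. Writing $\Psi_t(t,s)-\Psi_t(t,s_k)=\int_{s_k}^s\Psi_{ts}$ and using Minkowski's inequality gives $\|g'\|_2\le2XA(X)\|f\|_2$.

On $I=[t_0,t_0+1/X]$, the phase $\Psi(t,s_k)$ differs by at most $cn$ from
$$\Psi(t,s_0)+\Psi(t_0,s_k)-\Psi(t_0,s_0)+kX(t-t_0).$$
By Parseval, $\|\sum b_ke^{i\Psi(\cdot,s_k)}\|_{L^2(I)}\le(\sqrt{2\pi}+1)|I|^{1/2}|b|$ for constant vectors $b$. Expand $g$ about a point where $|g|$ is minimal on $I$. This gives
$$\Big\|\sum_k g_ke^{i\Psi(\cdot,s_k)}\Big\|_{L^2(I)}\le4\big(\|g\|_{L^2(I)}+X^{-1}\|g'\|_{L^2(I)}\big).$$
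Square-summing over $I$ finishes the proof. $\square$

**Proposition 2.3.** *There is $c_0=c_0(\delta)>0$ such that the following holds for $u=e^{-it\Lambda}f$ of frequency $\sim1$ on $\mathbb T_R$.*

(a) $\|u\|_{L^4([0,R^{4/3}]\times\mathbb T_R)}\lesssim\|f\|_2$.

(b) *If $\operatorname{Lip}\gamma\le c_0$, then $\int_0^{T_R}|u(t,\gamma(t))|^2dt\lesssim\|f\|_2^2$.*

(c) *If $R=\infty$, the intervals $I_1,\dots,I_k$ are disjoint, and $\operatorname{Lip}\gamma_j\le c_0$, then*
$$\sum_j\int_{I_j}|u(t,\gamma_j(t))|^2dt\lesssim\log(k+1)\|f\|_2^2 .$$

*Proof.* Bounded $R$ is trivial, so let $R$ be large.

**(a)** For $R=\infty$ this is the usual Strichartz estimate. Let $R<\infty$, $T=R^{4/3}$ and $\omega(\xi)=|\xi|^{1/2}$. We may assume that $f=R^{-1}\sum a_\xi e^{ix\cdot\xi}$ has spectrum in a disc of small fixed radius $c$, centred at $\xi_0$. Put $e=\xi_0/|\xi_0|$. Inserting a Fejér weight in time gives
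$$\|u\|_{L^4}^4\lesssim R^{-2/3}\sum|a_\xi a_{\xi+\eta}a_{\xi+\eta'}a_{\xi+\eta+\eta'}| .$$
The sum is over $|\eta'|\le|\eta|=:r$ with
$$|\omega(\xi)-\omega(\xi+\eta)-\omega(\xi+\eta')+\omega(\xi+\eta+\eta')|\le1/T .$$
In each of three cases we group the four frequencies into two pairs, so that either pair determines the other in $O(R^{2/3})$ ways. Then (a) follows from $xy\le x^2+y^2$.

*Case $r\le CT^{-1/2}$, with $C$ large.* Use the pairs $(\xi,\xi+\eta)$ and $(\xi+\eta',\xi+\eta'+\eta)$. There are $O(R^2/T)$ choices of $\eta'$.

*Case $r>CT^{-1/2}$ and $|\eta\cdot e|\ge r/4$.* Use the same pairs. The function $F=(\omega(\cdot+\eta)-\omega)/r$ is $O(c)$-close in $C^3$ to $r^{-1}\eta\cdot\nabla\omega$, whose gradient does not vanish. Measure the polar angle $\varphi$ from $\eta$. The level curves of the latter function are $|\xi|=\mathrm{const}\cdot\cos^2\varphi$. Their curvature is comparable to $3\cos^4\varphi+6\cos^2\varphi\sin^2\varphi\gtrsim1$. Lemma 2.1 with $w=1/(rT)$ bounds the count by
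$$1+R^2/T+T^{1/2}+RT^{-1/3}\lesssim R^{2/3}.$$

*Case $r>CT^{-1/2}$ and $|\eta\cdot e|<r/4$.* Use the pairs $\xi_*\pm p$ and $\xi_*\pm p'$, where $p=(\eta+\eta')/2$, $p'=(\eta-\eta')/2$ and $\xi_*=\xi+p$. Let
$$g(p)=\omega(\xi_*+p)+\omega(\xi_*-p)-2\omega(\xi_*),\qquad H(p)=|\xi_0|^{-3/2}\big(\tfrac12|p|^2-\tfrac34(p\cdot e)^2\big).$$
Then $g(p)=H(p)+O(c|p|^2)$ and $|g(p)-g(p')|\le1/T$. Moreover
$$H(p)+H(p')=\tfrac12\big(H(\eta)+H(\eta')\big)\gtrsim\big(\tfrac12-\tfrac3{64}-\tfrac14\big)r^2 .$$
Hence $H(p)\sim H(p')\sim r^2$ and $|p|\sim|p'|\sim r$.

Fix $\xi_*$ and $p$. The function $F(x)=|p|^{-2}g(|p|x)$ is $O(c)$-close in $C^3$ to $H$ on $\{|x|\sim1,\ H\gtrsim1\}$. There the level curves of $H$ are nondegenerate hyperbolas. Apply Lemma 2.1 with diameter $O(1)$, $Y\sim rR$ and $w\sim(r^2T)^{-1}$. The number of $p'$ is
$$\lesssim1+R^2/T+T^{1/2}+RT^{-1/2}\lesssim R^{2/3}.$$

**(b)** By $TT^*$ and Poisson summation, we must bound the operator on $L^2(0,T_R)$ with kernel
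$$\sum_{m\in\mathbb Z^2}K(t-s,\gamma(t)-\gamma(s)+Rm),\qquad K(t,x)=\int e^{i(x\cdot\xi-t|\xi|^{1/2})}\chi(\xi)^2\,d\xi .$$
For $R=\infty$ only $m=0$ occurs. Unless $|x|\sim|t|$, we have $K=O((1+|t|+|x|)^{-10})$. For small $c_0$ this handles $m=0$, and all contributions from outside that region.

Where $|x|\sim|t|\gtrsim1$, stationary phase gives, with $A$ smooth and compactly supported away from $0$,
$$K(t,x)=|t|^{-1}A(x/t)\,e^{-it|t|/(4|x|)}+O(t^{-2}).$$
Fix $m\ne0$, and put $D=R|m|$ and $x=\gamma(t)-\gamma(s)+Rm$. In the remaining region $|t-s|\sim D$, so $D\lesssim T_R$. The error term contributes $O(D^{-1})$ by Schur's test.

Split the main term into squares of side a small multiple of $D$. Each row and column contains $O(1)$ of them. On each square the amplitude is $O(D^{-1})$ and its $s$-derivative is $O(D^{-2})$. By the fundamental theorem of calculus in $s$, the amplitude contributes a factor $O(D^{-1})$ to the norm.

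Since $|x|=D(1+O(c_0))$, the phase $\Psi=(t-s)^2/(4|x|)$ satisfies $\Psi_{ts}=-(1+O(c_0))/(2D)$. After rescaling, Lemma 2.2 bounds the kernel $e^{\pm i\Psi}$ in operator norm by $CD^{1/2+\delta}$. The total is
$$\sum_{0<|m|\lesssim T_R/R}(R|m|)^{-1/2+\delta}\lesssim T_R^{3/2+\delta}R^{-2}\le1 .$$

**(c)** The diagonal blocks of $TT^*$ are bounded as in (b). Off these blocks the kernel is $O(|t-s|^{-1})$. By Hilbert's inequality, the interaction between the first and second halves of the ordered intervals has norm $O(1)$. Now bisect $O(\log (k+1))$ times. $\square$

For a time interval $I=[t_0,t_1]$, put $d_\mu=\max(\mu^{3/8},\mu^{1/6})$ and
$$\|f\|_{Y_\mu}=\sup\big\{\|f(t,\gamma(t))\|_{L^2(I)}:\operatorname{Lip}\gamma\le c_0\langle\mu\rangle^{-1/2}\big\},$$
$$\|f\|_{S_\mu}=\|f\|_{L^\infty L^2}+d_\mu^{-1}\|f\|_{L^4}+d_\mu^{-2}\|f\|_{Y_\mu}.$$
If $|I|\le T_R$ and $f$ has frequency $\sim\mu$, then
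$$\|f\|_{S_\mu}\lesssim\|f(t_0)\|_2+d_\mu\|(\partial_t+i\Lambda)f\|_{L^{4/3}}.\tag{2.1}$$

To see this, rescale to unit frequency on $\mathbb T_{\mu R}$, where necessarily $\mu R\gtrsim1$. This produces the factors $\mu^{3/8}$ in $L^4$ and $\mu^{3/4}$ in $Y_\mu$. The rescaled interval consists of $O(1+\mu^{-5/6})$ pieces to which Proposition 2.3 applies. This proves the homogeneous estimate. Duality and the Christ–Kiselev lemma [CK], applied for each fixed curve, give the inhomogeneous one.

## 3. Structure of the equations

Fix a smooth solution on a compact interval $I=[t_0,t_1]$, of any length. With $r=13/4$, put
$$z_\mu=\begin{cases}\mu^{1/2-\delta}\dot P_\mu U,&\mu\le1,\\ \mu^r\dot P_\mu U,&\mu\ge1,\end{cases}\qquad z^*_\mu=\max(\mu^{-1/2},\mu^{3/2})\,z_\mu .$$
Throughout Sections 3 and 4 we assume only that $\sigma_\infty:=\sup_\mu\|z_\mu^*\|_{L^\infty(I\times\mathbb T_R)}$ is sufficiently small.

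### 3.1. Spaces of multilinear expressions

A *low atom* is a spatial translate of some $z_\mu$ or $\bar z_\mu$. For $\kappa\ge2$, the *high atoms of index $\kappa$* are the components of $\kappa^{N-1}P_\kappa\zeta$ and $\kappa^{N-1/2}P_\kappa(V,B)$. The high atoms of index $1$ are the low atoms.

Let $\varrho\ge\sigma_\infty$ be a small constant. We use two kinds of monomials, each with a cost.

- For the space $\mathcal A$: a product of $n\ge1$ low atoms. Its cost is $\varrho^n$.
- For the space $\mathcal H_\lambda$, $\lambda\ge1$: a product of $n-1\ge0$ low atoms and one factor $w^y$, where $w$ is a high atom of index $\kappa$. Its cost is
$$\varrho^n\max(\kappa/\lambda,\lambda/\kappa)\,\omega_\lambda(y),\qquad\omega_\lambda(y)=1+\lambda\min(|y|,1).$$

Each space consists of the superpositions $f=\int(\text{monomial})\,d\nu$. Here $\nu$ is a complex measure on the labels of the monomials, independent of $(t,x)$. The norm is the infimum of $\int\text{cost}\;d|\nu|$. These are Banach spaces, embedded in $L^\infty$ and $L^\infty L^2$ respectively. A subscript $+$ means that only $n\ge2$ is allowed. Define
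$$\|f\|_{\mathcal A^\rho}=\sup_{\lambda\ge1}\lambda^\rho\|P_\lambda f\|_{\mathcal A},\qquad\|f\|_{\mathcal H^s}=\sup_{\lambda\ge1}\lambda^s\|P_\lambda f\|_{\mathcal H_\lambda}.$$

The statement "$f\in X$" includes a bound $\|f\|_X\lesssim1$. At a given frequency $\lambda$, we write $\mathcal O(A)$ and $\mathcal O_+(A)$ for functions of norm $\lesssim A$ in $\mathcal H_\lambda$ and $\mathcal H_{\lambda,+}$. The constants in this subsection do not depend on $\varrho$. We choose $\varrho$ so that the power series below converge, and then regard it as fixed.

The following facts are immediate from the definitions.

- $\mathcal A\cdot\mathcal A\subset\mathcal A_+$, $\ \mathcal A\cdot\mathcal H_\lambda\subset\mathcal H_{\lambda,+}$, and $\mathcal A\subset\mathcal H_1$.
- $\|f\|_{\mathcal H_\lambda}\lesssim(\kappa/\lambda)\|f\|_{\mathcal H_\kappa}$ for $\kappa\gtrsim\lambda$.
- Translation by $y$ has norm at most $1$ on $\mathcal A$ and $\omega_\lambda(y)$ on $\mathcal H_\lambda$.

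Hence $m(D/\lambda)$ is bounded on $\mathcal A$ and $\mathcal H_\lambda$ for $m\in C_c^\infty$. The operators $\nabla$, $|D|$, $\Lambda$ act on the two scales with their usual orders, because their low-frequency parts have integrable kernels. From $\|c^y-c\|_{\mathcal A}\le|y|\|\nabla c\|_{\mathcal A}$ we get
$$\|[m(D/\lambda),c]g\|_{\mathcal H_{\lambda,+}}\lesssim\lambda^{-1}\|\nabla c\|_{\mathcal A}\|g\|_{\mathcal H_\lambda}.\tag{3.1}$$

Let $f'=\sum_{\kappa\ge\lambda/8}P_\kappa f$, and define $g'$ likewise. Then $P_\lambda(fg)=P_\lambda(fg'+gf'-f'g')$. It follows that $X=\mathcal A^\rho$ and $X=\mathcal A^\rho\cap\mathcal H^s$ satisfy $X\cdot X\subset X_+$, for $\rho>0$ and $s\ge2$. If $f,g\in\mathcal A^{5/4}\cap\mathcal H^s$, the same identity and (3.1) give
$$P_\lambda(fg)=fP_\lambda g+gP_\lambda f+\mathcal O_+(\lambda^{-s-1}).\tag{3.2}$$

### 3.2. The Dirichlet–Neumann operator

Let $\ell=\sqrt{(1+|\zeta|^2)|\xi|^2-(\zeta\cdot\xi)^2}$. Write $\operatorname{Op}$ for the quantization that places coefficients to the left of multipliers.

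**Lemma 3.1.** *Let $X=\mathcal A^\rho$ or $\mathcal A^\rho\cap\mathcal H^s$, with $1/4\le\rho\le r-1$ and $2\le s\le N-1$. Let $f$ be smooth, with $\Lambda f(t)\in L^2$ and $\nabla f,|D|f\in X$. Then:*

(i) $(G-|D|)f\in X_+$.

(ii) $\|\dot P_\mu(G-|D|)f\|_{\mathcal A_+}\lesssim\mu^{1/2}$ *for $\mu\le1$.*

(iii) *If $X=\mathcal A^{5/4}\cap\mathcal H^{N-3/2}$ and $\lambda\ge2$, then $P_\lambda Gf=\operatorname{Op}(\ell)P_\lambda f+\mathcal O_+(\lambda^{1-N})$.*

*Proof.* Flatten the domain by $x_3=\tau+H$, where $H=e^{\tau|D|}h$ and $\tau\le0$. In these coordinates, the gradient $W$ of the harmonic extension of $f$ satisfies
$$\nabla_{x,\tau}\cdot(1+\mathsf M)W=0,\qquad Gf=e_3\cdot(1+\mathsf M)W|_{\tau=0},$$
where
$$1+\mathsf M=\begin{pmatrix}(1+H_\tau)I_2&-\nabla H\\-\nabla H^T&\frac{1+|\nabla H|^2}{1+H_\tau}\end{pmatrix}.$$
The high frequencies of $\nabla_{x,\tau}H$ decay rapidly in $\tau$. The low frequencies contribute $\varrho\sum_{\mu\le1}\mu^{1/2+\delta}(1+\mu|\tau|)^{-10}$ to its norm. Hence
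$$\|\mathsf M(\tau)\|_X\lesssim\varrho(1+|\tau|)^{-1/2}.$$
Similarly, $\|\mathsf M(\tau)-\mathsf M(0)\|_{\mathcal A}\lesssim\varrho|\tau|$.

Let $\Delta_D$ be the Dirichlet Laplacian of the half-space. Then
$$W=W_0+\mathcal K(\mathsf MW),\qquad W_0=e^{\tau|D|}(\nabla f,|D|f),\qquad\mathcal K=-\nabla_{x,\tau}\Delta_D^{-1}\operatorname{div}.$$
By the method of images,
$$\mathcal KF(\tau)=-F_3(\tau)e_3+\int_{-\infty}^0k(\tau,\tau',D)F(\tau')\,d\tau' .$$
On each side of $\tau=\tau'$, the entries of $k$ are sums of smooth homogeneous symbols of degree one times $e^{-|\tau\pm\tau'||\xi|}$. So the convolution kernel of $\dot P_\mu k$ has norm $\lesssim\mu(1+\mu|\tau-\tau'|)^{-10}$ in $L^1((1+\mu|x|)^2dx)$. Summing over $\mu\le1$, the kernel of $P_1k$ has $L^1$ norm $\lesssim(1+|\tau-\tau'|)^{-1}$.

Since $\int(1+|\tau-\tau'|)^{-1}(1+|\tau'|)^{-1/2}d\tau'\lesssim1$, we obtain
$$\sup_\tau\|\mathcal K(\mathsf MW)\|_{X_+}\lesssim\varrho\sup_\tau\|W\|_X .$$
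Thus the Neumann series for $W$ converges. It also converges in $L^2(dx\,d\tau)$ to the true solution, because $-\mathcal K$ is an orthogonal projection. This proves (i). Part (ii) follows from
$$(G-|D|)f=\int e_3\cdot k(0,\tau',D)(\mathsf MW)(\tau')\,d\tau'$$
and $\int\mu(1+\mu|\tau'|)^{-10}|\tau'|^{-1/2}d\tau'\lesssim\mu^{1/2}$.

For (iii), use (3.2) and $\mathsf M\in\mathcal H^{N-1}$ to get $P_\lambda(\mathsf MW)=\mathsf MP_\lambda W+\mathcal O_+(\lambda^{1-N})$, uniformly in $\tau$. If $Q$ is a cutoff with $QP_\lambda=P_\lambda$, it follows that
$$P_\lambda W=\sum_{n\ge0}(\mathcal KQ\mathsf M)^nP_\lambda W_0+\mathcal O_+(\lambda^{1-N}).$$
The operator $\mathcal KQ$ is bounded for the norm $\sup_\tau(1+\lambda|\tau|)\|\cdot\|_{\mathcal H_\lambda}$. In this norm $P_\lambda W_0$ has size $\lambda^{3/2-N}$.

In the $n$-th term, first replace each $\mathsf M(\tau)$ by $\mathsf M(0)$. Then commute the entries of $\mathsf M(0)$ to the left, as in (3.1). Each step gains $\lambda^{-1}$, so the total error is $\mathcal O_+\big(\sum_nn^2(C\varrho)^n\lambda^{1/2-N}\big)$.

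What remains is the Neumann series of the constant-coefficient problem with matrix $A=1+\mathsf M(0)$ frozen at $x$. Its conormal derivative has symbol
$$\Big(A_{33}\sum_{i,j\le2}A_{ij}\xi_i\xi_j-\Big(\sum_{j\le2}A_{3j}\xi_j\Big)^2\Big)^{1/2}=\ell.\qquad\square$$

The proof of (i) also works in $X=H^{N-1/2}$ when $\|h\|_{H^{N+1/2}}$ is small. Hence $E(0)\lesssim\varepsilon$ in Theorems 1 and 2, uniformly in $R$.

By definition, $\nabla h$, $|D|h$, $\nabla\phi$ and $|D|\phi$ lie in $\mathcal A^{r-1}$. By (i), $V-\nabla\phi$ and $B-|D|\phi$ lie in $\mathcal A_+^{r-1}$. The definition of the high atoms and $\nabla\phi=V+B\zeta$ now give
$$V,B\in\mathcal A^{r-1}\cap\mathcal H^{N-1/2},\qquad\zeta,\ |D|h,\ \nabla\phi,\ |D|\phi\in\mathcal A^{r-1}\cap\mathcal H^{N-1}.$$
Consider the nonlinearity
$$\mathcal N:=(\partial_t+i\Lambda)U=(G-|D|)\phi+\tfrac i2\Lambda\big((1+|\zeta|^2)B^2-|\nabla\phi|^2\big).$$
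By Lemma 3.1,
$$\mathcal N\in\mathcal A_+^{r-3/2}\cap\mathcal H_+^{N-3/2},\qquad\|\dot P_\mu\mathcal N\|_{\mathcal A_+}\lesssim\mu^{1/2}\quad(\mu\le1).\tag{3.3}$$

From now on $z^*,z^{*\prime},\dots$ denote translates of functions $z_\mu^*$. In pointwise bounds, $\nu$ denotes a time-independent positive measure of mass $\lesssim1$.

The statements about $\mathcal A$ remain valid if the low atoms are defined with $r=19/4$. Those atoms are dominated by the $z^*$. Applying (3.3) in that setting gives, for our original $z_\mu$,
$$|(\partial_t+i\Lambda)z_\mu|\le\min(1,\mu^{1/2})\int|z^*z^{*\prime}|\,d\nu .\tag{3.4}$$

### 3.3. The high-frequency unknown

Let $D_t=\partial_t+V\cdot\nabla$. Let $a=-\partial_3p|_{x_3=h}$ be the Taylor coefficient, where $p$ is the pressure. We use the standard identities
$$D_tB=a-1,\qquad D_tV=-a\zeta,\qquad D_t\zeta=GV+\zeta\,GB,\qquad GB=-\nabla\cdot V,\tag{3.5}$$
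$$(1+|\zeta|^2)a=1-Gh-\tfrac12G(|V|^2+B^2)+V\cdot GV+B\,GB.\tag{3.6}$$
The first two are Euler's equations on the surface. The next two follow from $D_th=B$ and the chain rule, since $(V,B)$ is the trace of a harmonic gradient. Identity (3.6) is the normal derivative of Bernoulli's law.

Lemma 3.1 and (3.6) give $a-1\in\mathcal A^{5/4}\cap\mathcal H^{N-3/2}$, with norm $O(\varrho)$. In particular $a\ge1/2$.

We also need a time derivative of $a$. Define $B_f,V_f$ like $B,V$, with $f$ in place of $\phi$. The shape derivative formula [L] reads
$$\partial_t(Gf)=G(f_t-h_tB_f)-\nabla\cdot(h_tV_f).$$
For $f=h,V,B,|V|^2+B^2$, the functions $f_t$, $B_f$, $V_f$ lie in $\mathcal A^{5/4}$. Differentiating (3.6) therefore gives $D_ta\in\mathcal A^{1/4}$. Also $D_t\zeta\in\mathcal A^{5/4}$ by (3.5).

Define $\mathcal P$ and $L$ by
$$\mathcal P=D_t+i\operatorname{Op}(\sqrt{a\ell})=\partial_t+i\Lambda+L .$$
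Expand the symbol in powers of $(\zeta,a-1)$. For a cutoff $Q$ at frequency $\lambda\ge1$, this gives
$$LQ=i\lambda\sum_jc_j\,m_j(D/\lambda),\qquad\sum_j\|c_j\|_{\mathcal A^{5/4}}\|m_j\|_{C^{10}}\lesssim1,\tag{3.7}$$
with $c_j,m_j$ real and $m_j$ supported in a fixed annulus.

**Lemma 3.2.** *For $\lambda\ge2$ there is a $\mathbb C^2$-valued function $v_\lambda=\mathcal O(1)$ of frequency $\sim\lambda$ with $\mathcal Pv_\lambda=\mathcal O_+(1)$. Up to $\mathcal O_+(1)$, each high atom of index $\lambda$ is a finite sum of terms $m(D/\lambda)g$. Here $m\in C_c^\infty(\mathbb R^2\setminus0)$, and $g$ is a component of $v_\lambda$ or $\bar v_\lambda$.*

*Proof.* Let $Q$ be a cutoff with $QP_\lambda=P_\lambda$, and put
$$\eta=\lambda^{N-1}P_\lambda\zeta=\mathcal O(1),\qquad\psi=\lambda^{N-1}(P_\lambda V+\zeta P_\lambda B)=\mathcal O(\lambda^{-1/2}).$$
Apply $P_\lambda$ to (3.5), and use (3.1), (3.2) and Lemma 3.1(iii). The two terms $\pm\zeta P_\lambda a$ cancel, and we find
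$$D_t\psi=-a\eta+\mathcal O_+(\lambda^{-1/2}),\qquad D_t\eta=\operatorname{Op}(\ell)Q\psi+\mathcal O_+(1).$$
Moreover $Q\psi=\psi+\mathcal O_+(\lambda^{-3/2})$. Set
$$v_\lambda=\eta+iQ\operatorname{Op}(\sqrt{\ell/a})\,Q\psi .$$

Expand all symbols as in (3.7). By (3.1), composition multiplies symbols, up to errors that gain $\lambda^{-1}$ and lie in $\mathcal H_{\lambda,+}$. The commutator of $D_t$ with a coefficient lies in $\mathcal A$. For a multiplier $m=m(D/\lambda)$,
$$[D_t,m]g=\sum_k[V_k,m\partial_k]g+m\big((\nabla\cdot V)g\big)=\mathcal O_+(\|g\|_{\mathcal H_\lambda}).$$
Hence
$$D_tv_\lambda=\operatorname{Op}(\ell)Q\psi-i\operatorname{Op}(\sqrt{a\ell})\eta+\mathcal O_+(1)=-i\operatorname{Op}(\sqrt{a\ell})v_\lambda+\mathcal O_+(1).$$

Finally, $v_\lambda=\lambda^{N-1}P_\lambda(\zeta+i\Lambda V)+\mathcal O_+(1)$. This recovers $P_\lambda\zeta$ and $P_\lambda V$. We recover $P_\lambda B$ from $|D|B+\nabla\cdot V=-(G-|D|)B\in\mathcal H_+^{N-3/2}$. $\square$

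## 4. Normal form and weighted energy

Define the translation-invariant seminorm
$$[g]=\sup_{z^*}\|z^*g\|_{L^2(I\times\mathbb T_R)}.$$
Let $[f]'$ be the least constant such that $\iint|fg|\le[f]'[g]$ for all $g$. Then
$$[z^*g]'\le\|g\|_{L^2},\qquad\|f\|_{L^{4/3}}\le[f]'\sup_{z^*}\|z^*\|_{L^4},\qquad[Lb]'\lesssim\langle\lambda\rangle\|b\|_{L^2},\tag{4.1}$$
the last for $b$ of frequency $\sim\lambda$.

Let $e_\kappa(t)=\sup\|w(t)\|_2$, over high atoms $w$ of index $\kappa$. Let $\beta_\kappa=\sup[w]$ for $\kappa\ge2$, and $\beta_1=\sup[z^*]$. Put
$$\beta=\beta(I)=\|(\beta_\kappa)\|_{\ell^2},\qquad\tilde\beta_\lambda=\sup_\kappa\min(\kappa/\lambda,\lambda/\kappa)\beta_\kappa ,$$
and define $\tilde e_\lambda$ in the same way. Passing to these envelopes is bounded on $\ell^2$. Note that $\beta(I)^2$ is subadditive in $I$. For $\lambda<1$, the objects $\mathcal H_\lambda$, $\tilde e_\lambda$, $\tilde\beta_\lambda$ mean those for $\lambda=1$.

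From the definitions, $\|v_\lambda(t)\|_2\lesssim\tilde e_\lambda(t)$ and $[v_\lambda]\lesssim\tilde\beta_\lambda$. Every $F=\mathcal O_+(1)$ satisfies
$$\|F(t)\|_2\lesssim\sigma_\infty\tilde e_\lambda(t),\qquad\|F\|_{L^2}\lesssim\tilde\beta_\lambda,\qquad[F]\lesssim\sigma_\infty\tilde\beta_\lambda.\tag{4.2}$$
The identity $\nabla\phi=V+B\zeta$ gives $\|U\|_{H^{N-1/2}}+\|(e_\kappa)\|_{\ell^2}\lesssim E$. Also $\|P_1(V,B)\|_2\lesssim\|U\|_2+\sigma_\infty E$. By Lemma 3.2 and (4.2), after absorbing small terms,
$$E^2\sim\|U\|_2^2+\sum_\lambda\|v_\lambda\|_2^2,\qquad\beta^2\lesssim\beta_1^2+\sum_\lambda[v_\lambda]^2 .\tag{4.3}$$

**Lemma 4.1.** *Let $\lambda\in2^{\mathbb Z}$, and let $Q=\chi(D/\lambda)$ be a cutoff.*

(a) *If $F=\mathcal O_+(\min(1,\lambda^{1/2}))$, there is $b$ of frequency $\sim\lambda$ with*
$$\|b(t)\|_2\lesssim\sigma_\infty\tilde e_\lambda(t),\qquad\|b\|_{L^2}+[\mathcal Pb-QF]'\lesssim\tilde\beta_\lambda .$$

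(b) *If $\|F\|_{\mathcal A_+}\lesssim\min(1,\lambda^{1/2})$, there is $b$ of frequency $\sim\lambda$ with*
$$|b|\le\int|z^*z^{*\prime}|\,d\nu,\qquad|(\partial_t+i\Lambda)b-QF|\le\int|z^*z^{*\prime}z^{*\prime\prime}|\,d\nu .$$

*Proof.* We treat each monomial of $F$ and then integrate. In (a), the cost of the monomial lets us lose the factors $\max(\kappa/\lambda,\lambda/\kappa)$ and $\omega_\lambda(y)$.

Monomials with three or more factors need no correction. By (4.1) and (4.2), neither does the error from substituting Lemma 3.2 into a quadratic monomial. This leaves $Q(z\cdot m(D/\kappa)g^y)$. Here $z$ is a low atom of frequency $\mu$. The function $g$ is a component of $v_\kappa$ or $\bar v_\kappa$, or else a low atom, in which case $\kappa$ now denotes its frequency.

Write $\dot z=(\partial_t+i\iota_1\Lambda)z$ and $\dot g=(\partial_t+i\iota_2\Lambda)g$, where $\iota_j=-1$ for conjugated factors and $\iota_j=1$ otherwise. Let $T$ be the bilinear multiplier with symbol
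$$\frac{\chi((\xi_1+\xi_2)/\lambda)\,\tilde\chi(\xi_1/\mu)\,m(\xi_2/\kappa)}{i\Phi},\qquad\Phi=|\xi_1+\xi_2|^{1/2}-\iota_1|\xi_1|^{1/2}-\iota_2|\xi_2|^{1/2},$$
where the cutoff $\tilde\chi(D/\mu)$ fixes $z$. For $b=T(z,g^y)$ we have
$$(\partial_t+i\Lambda)b=Q(z\cdot m(D/\kappa)g^y)+T(\dot z,g^y)+T(z,\dot g^y).$$

*The kernel of $T$.* We claim that its $L^1$ norm is $\lesssim\min(\mu,\kappa,\lambda)^{-1/2}$ (compare [Z]). By concavity, $|\Phi|\gtrsim\min(\mu,\kappa,\lambda)^{1/2}$. This settles the case of comparable frequencies.

Otherwise, take as variables the smallest frequency $\xi$ and a large one $\xi'$. Then
$$\Phi=\pm|\xi|^{1/2}\pm\big(|\xi'+\xi|^{1/2}\pm|\xi'|^{1/2}\big).$$
The difference of the two large terms is a symbol of size $|\xi||\xi'|^{-1/2}$. So for all signs,
$$|\partial_\xi^j\partial_{\xi'}^k\Phi|\lesssim|\Phi|\,|\xi|^{-|j|}|\xi'|^{-|k|}.$$
This proves the claim, and also shows rapid decay of the kernel at the dual scales.

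The loss $\max(1,\lambda^{-1/2})$ is paid by the hypothesis on $F$. A loss $\mu^{-1/2}$ from a low atom with $\mu<1$ is paid by replacing $z$ with $z^*$, or by (3.4) if that atom is differentiated. This proves (b). In (a) it gives both bounds on $b$, and the bound on $T(\dot z,g^y)$. It remains to estimate $Lb+T(z,\dot g^y)$.

*Case 1: $g$ is a low atom.* The second term was just treated. For $Lb$ use (4.1). Since $\lambda\lesssim\max(\mu,\kappa)$, the factor $\langle\lambda\rangle$ is absorbed by passing to starred atoms.

*Case 2: $g$ comes from $v_\kappa$, and $\kappa,\lambda\lesssim\langle\mu\rangle$.* By Lemma 3.2 and (3.7), $\|\dot g\|_{L^2}\lesssim\kappa\tilde\beta_\kappa$. The factors $\kappa$ and $\langle\lambda\rangle$ are absorbed by replacing $z$ with $z^*$.

*Case 3: $g$ comes from $v_\kappa$, and $\kappa\sim\lambda\gg\langle\mu\rangle$.* If $\iota_2=1$, then $\|\dot g+Lg\|_{L^2}\lesssim\tilde\beta_\kappa$. If $\iota_2=-1$, this bound loses only $\lambda^{1/2}$, because $V\cdot\nabla$ is real. In that case $|\Phi|\sim\lambda^{1/2}$ compensates.

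So we must bound $LT(z,g^y)-T(z,(Lg)^y)$. Write $T(z,g^y)=\int K(y_1,y_2)z^{y_1}g^{y'}dy_1dy_2$, with $y'=y+y_2$. For a term $c\,p$ of (3.7), where $p=\lambda m_j(D/\lambda)$, the integrand is $K$ times
$$c\,[p,z^{y_1}]g^{y'}+(c-c^{y'})z^{y_1}p\,g^{y'}.$$
The commutator costs one derivative of $z$, which is absorbed by $z^*$. For the second term,
$$\lambda\|c-c^{y'}\|_{\mathcal A}\lesssim\omega_\lambda(y)(1+\lambda|y_2|)\|c\|_{\mathcal A^{5/4}}.$$
The first factor is paid by the cost, and the second by the decay of $K$. Now (4.1) finishes the proof. $\square$

Let $\alpha(t)=\sup_\mu\|z_\mu(t)\|_\infty$, and let $K$ be a large constant. Let $\Gamma_\lambda$ be the set of Lipschitz curves with
$$|\gamma'(t)|\le\vartheta(t):=K\big(\lambda^{-1/2}+\alpha(t)\big).$$
For smooth $\rho\ge0$, put
$$\|\rho\|_{\Gamma_\lambda}=\|\rho\|_{L^\infty}+\sup_{\gamma\in\Gamma_\lambda}\int_I(\rho+|\nabla\rho|)(t,\gamma(t))\,dt .$$

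**Proposition 4.2.** *For a suitable $K=K(N,\delta)$ and all $\lambda\ge2$,*
$$\sup_IE\lesssim E(t_0)+\beta,\tag{4.4}$$
$$\iint_{I\times\mathbb T_R}\rho|v_\lambda|^2\lesssim\|\rho\|_{\Gamma_\lambda}\big(\tilde e_\lambda(t_0)^2+\tilde\beta_\lambda^2\big).\tag{4.5}$$

*Proof.* Write $v=v_\lambda$. Let $Z=(i\Lambda+L)Q'$, where $Q'$ is a cutoff that fixes all functions of frequency $\sim\lambda$. By (3.7),
$$S:=Z+Z^*=i\lambda\sum_j[c_j,m_j(D/\lambda)].$$
Hence $Sv=\mathcal O_+(1)$ and $[Sf]'\lesssim\|f\|_{L^2}$. For real $q$, and $f$ of frequency $\sim\lambda$,
$$\frac d{dt}\langle f,qv\rangle=\langle f,(q_t-[q,Z])v\rangle+\langle\mathcal Pf-Sf,qv\rangle+\langle f,q\mathcal Pv\rangle .$$

Suppose that $q$ has spectrum in $|\xi|\ll\lambda$. Apply Lemma 4.1(a) to $F=2\mathcal Pv-Sv$, with a cutoff $Q$ that fixes $qv$. Subtracting the identities for $f=v$ and $f=b$ gives
$$\frac d{dt}\Re\langle v-b,qv\rangle=\Re\langle v-b,(q_t-[q,Z])v\rangle+\mathrm{err},\qquad\int_I|\mathrm{err}|\lesssim\|q\|_\infty\tilde\beta_\lambda^2 .\tag{4.6}$$
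Indeed, the error consists of $\langle\mathcal Pb-QF-Sb,qv\rangle$ and $\langle b,q\mathcal Pv\rangle$.

Take $q=1$ and sum over $\lambda$. The Hamiltonian $\frac12\int(h^2+\phi G\phi)$ is conserved, and it is comparable to $\|U\|_2^2$ by Dirichlet's principle. Together with (4.3), this proves (4.4).

For (4.5), normalize $\|\rho\|_{\Gamma_\lambda}=1$ and define
$$q_0(t,x)=\sup\Big\{\int_t^{t_1}\rho(s,\gamma(s))\,ds:\ \gamma\in\Gamma_\lambda,\ \gamma(t)=x\Big\}.$$
Then $0\le q_0\le1$ and $q_0(t_1)=0$. Translating curves shows that $|\nabla q_0|\le1$. By dynamic programming, $q_0$ is Lipschitz and
$$-\partial_tq_0=\rho+\vartheta|\nabla q_0|\quad\text{a.e.}$$

Choose a Schwartz function $\varphi\ge0$ of integral one, with $\varphi(0)>0$ and small Fourier support. Put $\varphi_\lambda=\lambda^2\varphi(\lambda\,\cdot)$ and $q=\varphi_\lambda*q_0$. Then
$$\varphi_\lambda*\rho+\vartheta|\nabla q|\le-q_t\lesssim K .$$
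Every $c\in\mathcal A$ satisfies $|c(t,x)|\lesssim\alpha(t)\|c\|_{\mathcal A}$. So (3.7) gives
$$|[q,Z]v|\le(\lambda^{-1/2}+\alpha)\int|\nabla q^{y_1}||v^{y_2}|\,d\nu\le K^{-1}\int|q_t^{y_1}||v^{y_2}|\,d\nu ,$$
with $\nu$ independent of $K$.

Let $\mathcal W=\sup_y\iint|q_t^y||v|^2$, which is finite. Integrate (4.6) for every translate of $q$. Since $\iint|q_t^y||b|^2\lesssim K\tilde\beta_\lambda^2$, Cauchy–Schwarz yields
$$\mathcal W\le C\big(\tilde e_\lambda(t_0)^2+\tilde\beta_\lambda^2\big)+CK^{-1}\mathcal W+CK^{1/2}\tilde\beta_\lambda\mathcal W^{1/2}.$$
For large $K$ this gives $\mathcal W\lesssim\tilde e_\lambda(t_0)^2+\tilde\beta_\lambda^2$.

Finally, $v$ has frequency $\sim\lambda$, so $|v|^2\le\int\varphi_\lambda*|v^y|^2\,d\nu(y)$; we may take $\varphi$ even. Hence $\iint\rho|v|^2\lesssim\mathcal W$. $\square$

## 5. Proof of Theorem 1

Define
$$\sigma_4=\sup_\mu\langle\mu\rangle^3\|z_\mu^*\|_{L^4},\qquad\sigma_2=\sup_\mu\langle\mu\rangle^{7/4}\|z_\mu^*\|_{Y_\mu},\qquad\sigma=\sigma_\infty+\sigma_4+\sigma_2 .$$
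For smooth solutions, $\sigma$ is continuous in the endpoints of $I$. When $I=\{t_0\}$, we have $\sigma=\sigma_\infty\lesssim E(t_0)$. The next proposition does not assume that $E$ is small.

**Proposition 5.1.** *There is $\sigma_0>0$ such that, if $|I|\le T_R$ and $\sigma\le\sigma_0$, then*
$$\sup_IE\lesssim E(t_0),\qquad\beta\lesssim\sigma E(t_0),\qquad\|\dot P_\mu U\|_{S_\mu}\lesssim\langle\mu\rangle^{23/8-N}E(t_0),\qquad\sigma\lesssim E(t_0).$$

*Proof.* Put $E_1=E(t_0)+\beta$. By (4.4), $E\lesssim E_1$ on $I$.

**Step 1: Strichartz bounds with loss of derivatives.** Let $f$ have frequency $\sim\mu$, with $\|f(t_0)\|_2\lesssim E_1$ and $(\partial_t+i\Lambda)f=\mathcal O_+(\min(1,\mu^{1/2}))$. Take $b$ from Lemma 4.1(a). By (4.1),
$$\|(\partial_t+i\Lambda)(f-b)\|_{L^{4/3}}\lesssim\langle\mu\rangle\beta .$$
Bernstein's inequality gives $\|b\|_{S_\mu}\lesssim\langle\mu\rangle^{1/4}\|b\|_{L^2\cap L^\infty L^2}$. So (2.1) yields $\|f\|_{S_\mu}\lesssim\langle\mu\rangle^{11/8}E_1$.

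By (3.3) and Lemma 3.2, this applies to $\langle\mu\rangle^{N-3/2}\dot P_\mu U$ and to $\lambda^{-1}v_\lambda$. Thus
$$\|\dot P_\mu U\|_{S_\mu}\lesssim\langle\mu\rangle^{23/8-N}E_1,\qquad\|v_\lambda\|_{L^4}\lesssim\lambda^{11/4}E_1.\tag{5.1}$$
It follows that $\sigma\lesssim E_1$. At low frequencies this uses $\delta<1/6$. At high frequencies it uses
$$3+\tfrac{19}4+\tfrac38+\tfrac{23}8=11\le N,\qquad\tfrac74+\tfrac{19}4+\tfrac34+\tfrac{23}8<11 .$$
In particular $\beta_1\le\sigma_4^2\lesssim\sigma E_1$.

**Step 2: bilinear bounds.** Let $z^*$ be a translate of $z_\mu^*$, and put $s=c_0\langle\mu\rangle^{-1/2}$.

If $K\lambda^{-1/2}>s/2$, then $\lambda\lesssim\langle\mu\rangle$. Hölder's inequality and (5.1) give
$$\|z^*v_\lambda\|_{L^2}\lesssim\langle\mu\rangle^{-3}\lambda^{11/4}\sigma E_1\lesssim\lambda^{-1/4}\sigma E_1 .$$

Now let $K\lambda^{-1/2}\le s/2$. Every $\gamma\in\Gamma_\lambda$ satisfies $|\gamma'|\le s+Cs^{-3}\alpha^4$. Moreover $\|\alpha\|_{L^4}\lesssim\sum_\kappa\kappa^{1/2}\|z_\kappa\|_{L^4}\lesssim1$. So $\gamma=\gamma_1+\gamma_2$, where $\operatorname{Lip}\gamma_1\le s$ and $\gamma_2$ has length $O(\langle\mu\rangle^{3/2})$.

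Cover the image of $\gamma_2$ by $O(\langle\mu\rangle^{5/2})$ discs of radius $\langle\mu\rangle^{-1}$. For $\rho=|z^*|^2$, frequency localization gives
$$\sup_{|x'|\le1/\langle\mu\rangle}(\rho+|\nabla\rho|)(t,x+x')\le\langle\mu\rangle\int\rho^y(t,x)\,d\nu(y).\tag{5.2}$$
Therefore
$$\|\rho\|_{\Gamma_\lambda}\lesssim\sigma_\infty^2+\langle\mu\rangle^{7/2}\|z_\mu^*\|_{Y_\mu}^2\lesssim\sigma^2 .$$

Combining this with (4.5) and the first case,
$$[v_\lambda]\lesssim\sigma\big(\lambda^{-1/4}E_1+\tilde e_\lambda(t_0)+\tilde\beta_\lambda\big).$$
By (4.3), $\beta\lesssim\sigma(E(t_0)+\beta)$. For small $\sigma_0$ we absorb $\beta$, and all the claims follow. $\square$

*Proof of Theorem 1.* Suppose $E\le\varepsilon_1:=C_1\varepsilon$ on $[0,T]$. By Proposition 5.1 and continuity, $\sigma\lesssim\varepsilon_1$ on every subinterval $I$ of length at most $T_R$. Hence $\beta(I)\lesssim\varepsilon_1^2$. By subadditivity,
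$$\beta([0,T])^2\lesssim(1+T/T_R)\varepsilon_1^4 .$$
Now apply (4.4) once, on all of $[0,T]$:
$$\sup_{[0,T]}E\le C\varepsilon+C(1+T/T_R)^{1/2}\varepsilon_1^2 .$$
Take $C_1$ large, then $c$ small. For $T\le cT_R\varepsilon^{-2}$ the right side is at most $\varepsilon_1/2$. A continuity argument concludes the proof. $\square$

## 6. Proof of Theorem 2

We first count exact resonances. Sorting frequencies by their fourth-power-free parts is an idea of Kartashova [K].

**Lemma 6.1.** *Let $p\in\mathbb Z^2$ and $\tau>0$. The number of $n\in\mathbb Z^2$ with $0<|n|,|p-n|\le X$ and $|n|^{1/2}+|p-n|^{1/2}=\tau$ is $O(X^\delta)$, for every $\delta>0$.*

*Proof.* A circle $|n|=\mathrm{const}\le X$ contains $X^{o(1)}$ lattice points, so it suffices to count values of $|n|$. Write $|n|^2=k_1m_1^4$ and $|p-n|^2=k_2m_2^4$, with $k_1,k_2$ free of fourth powers. The fourth roots of distinct such integers are linearly independent over $\mathbb Q$ [B]. So if $k_1\ne k_2$ for one solution, then $\tau$ determines the set $\{|n|,|p-n|\}$.

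Otherwise $\tau$ determines $k=k_1=k_2$ and $m=m_1+m_2$, and we must count $d=m_1-m_2$. Heron's formula for the triangle with vertices $0,n,p$ gives
$$16\det(n,p)^2=A_1A_2,\qquad A_1=|p|^2-km^2d^2\ge0,\qquad A_2=k(m^2+d^2)^2-4|p|^2\ge0 .$$
At most six values of $d$ make $A_1A_2=0$. For the others, write $A_1=gj^2$ with $g$ squarefree. Since $A_1A_2$ is a square, $g$ divides $A_2$. Also
$$km^4A_2\equiv(km^4-|p|^2)^2\pmod{A_1}.$$
So $g$ divides $km^4-|p|^2=\tau^4-|p|^2$. This integer is positive, by strict subadditivity of the square root. Hence there are $X^{o(1)}$ choices of $g$.

For each $g$ we have $(kmd)^2+kgj^2=k|p|^2$. The number of integers of this norm in $\mathbb Q(\sqrt{-kg})$ is at most six times the number of divisors of $k|p|^2$. This is $X^{o(1)}$. $\square$

By Theorem 1 we may assume that $R$ is large. We need two estimates for free waves.

First, let $u_j=e^{-it\Lambda}f_j$ have mean zero and frequencies $\lesssim R^6$, and let $|I|=R^{1000}$. Then
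$$\|u_1u_2\|^2_{L^2(I\times\mathbb T_R)}\lesssim|I|R^{-2+\delta}\|f_1\|_2^2\|f_2\|_2^2.\tag{6.1}$$
Indeed, the frequencies are $2\pi n/R$ with $|n|\lesssim R^7$. A difference of two sums $|n|^{1/2}+|n'|^{1/2}$ is an algebraic integer of degree at most $256$, with conjugates $O(R^{7/2})$. If it is nonzero, its norm is at least $1$ in absolute value. So distinct time frequencies of $u_1u_2$ are separated by $\gtrsim R^{-893}$, and they are almost orthogonal on $I$. Lemma 6.1 and Cauchy–Schwarz give (6.1).

Second, let $u=e^{-it\Lambda}f$ have frequency $\sim\mu\le R$, and let $|J|\sim R^2$. Then
$$\sup_x\int_J|u(t,x)|^2dt\lesssim\langle\mu\rangle^{3/2}R^\delta\|f\|_2^2.\tag{6.2}$$
Indeed, a window of time frequencies of width $R^{-2}$ corresponds to $O(\langle\mu\rangle^{3/2})$ values of $|n|^2$. Each is attained $O(R^\delta)$ times.

Now suppose $E\le\varepsilon_1=C_1\varepsilon$ on $[0,T]$. Trivially $\beta(J)^2\lesssim|J|\varepsilon_1^4$ on every subinterval $J$. We claim that
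$$\beta(I)^2\lesssim|I|R^{-2+6\delta}\varepsilon_1^4\qquad\text{when }|I|=R^{1000}.\tag{6.3}$$

Only $\mu\gtrsim1/R$ occurs. By (3.3), Lemma 3.2 and (4.2), at each time
$$\|z_\mu^*\|_2\lesssim R^\delta\langle\mu\rangle^{-4}\varepsilon_1,\qquad\|(\partial_t+i\Lambda)z_\mu^*\|_2\lesssim\langle\mu\rangle^{-4}\varepsilon_1^2,\qquad\|(\partial_t+i\Lambda)v_\lambda\|_2\lesssim\lambda\varepsilon_1^2 .$$
Since $R^{1006}\varepsilon_1\le1$, Duhamel's formula and Minkowski's inequality transfer (6.1) and (6.2) to $z_\mu^*$, and (6.1) to $v_\lambda$ for $\lambda\le R^6$. The norms of the data become $R^\delta\langle\mu\rangle^{-4}\varepsilon_1$ and $\varepsilon_1$ respectively.

By (4.3), we must estimate the products $z_\mu^*z^*_{\mu'}$ and $z_\mu^*v_\lambda$, with arbitrary translations. There are three cases.

- *A starred factor has frequency greater than $R$.* It is then $O(R^{-2}\varepsilon_1)$ in $L^\infty$. Put the other factor in $L^2_x$.
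- *$\mu,\mu'\le R$ and $\lambda\le R^6$.* Use (6.1). There are $O(\log R)$ values of $\lambda$.
- *$\mu\le R$ and $\lambda>R^6$.* Divide $I$ into intervals $J$ of length $\sim R^2$. On $J$, a curve in $\Gamma_\lambda$ moves by $O(1/R)$. By (5.2) and (6.2), $\||z_\mu^*|^2\|_{\Gamma_\lambda}\lesssim R^{3\delta}\varepsilon_1^2$ on $J$. Apply (4.5), sum over $\lambda$, and use $\beta(J)\lesssim\varepsilon_1$. Each $J$ contributes $O(R^{3\delta}\varepsilon_1^4)$.

This proves (6.3). Hence
$$\beta([0,T])^2\lesssim(R^{1000}+TR^{-2+6\delta})\varepsilon_1^4 .$$
Now (4.4) closes the bootstrap for $T\le cR^{2-6\delta}\varepsilon^{-2}$. Since $\delta$ is arbitrary, Theorem 2 follows. $\square$

## 7. Proof of Theorem 3

Take $\delta=1/20$, and let $U^0=e^{-it\Lambda}U_0$. Write $\sigma[F]$, $\sigma_4[F]$, and so on, for the norms of Section 5 with $F$ in place of $U$. The standard bounds for $G$ [ABZ, L] give $E(0)\le C(M)$. Let $d\le\sigma_0/4$ be a small number depending on $M$, chosen at the end.

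**The linear solution.** If $\theta$ is small in terms of $M$ and $d$, then on $[0,\infty)$
$$\sigma_\infty[U^0]+\sigma_4[U^0]+\sup_\mu\|z_\mu^*(0)\|_{L^4_x}\le d .\tag{7.1}$$
Indeed, by (2.1) and Bernstein's inequality, frequency $\mu$ contributes at most $CM\min(\mu^{1/10},\mu^{-1})$ to these quantities, and also to $\sigma_2[U^0]$. So only a bounded range of $\mu$ matters. For each such $\mu$, both $\dot P_\mu U^0$ and its time derivative are $O_\mu(\theta)$ in $L^4_{t,x}$. Hence $\dot P_\mu U^0=O_\mu(\theta)$ in $L^\infty_t(L^4_x\cap L^\infty_x)$.

The norm $\sigma_2[U^0]$ need not be small. However, $[0,\infty)$ can be divided into $k(M)$ intervals on each of which $\sigma_2[U^0]\le\sigma_0/2$. Again only a range of $\mu$ depending on $M$ matters. For each such $\mu$, choose successive intervals on which its contribution equals $\sigma_0/2$. By Proposition 2.3(c), their number $k$ satisfies $k\le C(M)\log(k+1)$. Take the common refinement of these partitions.

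**The bootstrap.** Assume $\sigma[U-U^0]\le d$ on $[0,T]$. Then $\sigma[U]\le\sigma_0$ on each interval of the partition, up to time $T$. Applying Proposition 5.1 on these intervals in turn gives $E\le M'$ on $[0,T]$, where $M'$ depends only on $N$ and $M$. Together with (2.1) for $U^0$, it also gives
$$\|\dot P_\mu(U-U^0)\|_{L^\infty\cap L^4\cap Y_\mu}\le M'\min(\mu^{1/6},\mu^{4-N}).\tag{7.2}$$

By (7.1), $\sigma_\infty[U]+\sigma_4[U]\le2d$ on all of $[0,T]$. By (3.3), we may apply Lemma 4.1(b) on $[0,T]$ to $F=\langle\mu\rangle^{7/4}\dot P_\mu\mathcal N$. The resulting $b$ satisfies
$$\|b(0)\|_2+\|b\|_{L^2_{t,x}\cap L^\infty_{t,x}}\lesssim d^2,\qquad\|(\partial_t+i\Lambda)b-F\|_{L^{4/3}}\lesssim d^3 .$$
Apply (2.1) to $\langle\mu\rangle^{7/4}\dot P_\mu(U-U^0)-b$, and use Bernstein's inequality. The loss is at most $\langle\mu\rangle^{11/8}$, so
$$\|\dot P_\mu(U-U^0)\|_{L^\infty\cap L^4\cap Y_\mu}\lesssim d^2 .\tag{7.3}$$

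Take the geometric mean of (7.2) and (7.3), with weights $1/3$ and $2/3$. Since $1/18>\delta$ and $(N-4)/3>3+19/4$, we obtain
$$\sigma[U-U^0]\le C(M')^{1/3}d^{4/3}\le d/2$$
for small $d$. By continuity, the bootstrap assumption holds throughout the lifespan. Thus $E\le M'$ and $a\ge1/2$ there, and the solution is global. $\square$
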